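\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Afp}{\mathbb{A}_f^p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ig}{\mathrm{Ig}}
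\newcommand{\IH}{\mathrm{IH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{On the unitarity of the cohomology of Igusa varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the irreducible constituents of the pure middle cohomology of Igusa varieties of Hodge type are unitary representations of $J_b(\Q_p)\times G(\Afp)$. This holds for every Newton stratum and every automorphic coefficient system, under an identification of $\bar\Q_\ell$ with $\CC$ that depends only on $p$ and $\ell$. The proof uses no automorphic input. We realize Hecke correspondences as Chern classes, and show that a failure of positivity would contradict hard Lefschetz for the intersection cohomology of a large product of compactified projective bundles.
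\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cohomology of a Shimura variety at a prime $p$ of bad reduction is built from two ingredients. The local one is the sheaf of nearby cycles. At parahoric level it is governed by local models. These were constructed for all reductive groups by Ansch\"utz--Gleason--Louren\c{c}o--Richarz \cite{AGLR}, who also identified the trace of Frobenius on nearby cycles with an element of the Bernstein center.

The global ingredient is the cohomology of the strata of the special fiber. Since the work of Harris--Taylor \cite{HT01} and Mantovan \cite{Man05}, it is organized by the Igusa varieties, see also \cite{CS17,DvHKZ24}. The alternating sum of their cohomology groups is accessible through trace formulas \cite{Shi09,BMS22}. Individual groups are understood in special situations, such as degree zero \cite{KS21}, the generic part \cite{CS17}, and the Harris--Taylor case \cite{Boy09}. In general, Caraiani--Hamann--Zhang \cite{CHZ26} expect the intersection cohomology of Igusa stacks to be governed by Arthur's conjectures.

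Over the complex numbers, the interior cohomology of a Shimura variety is a unitary representation, because Hodge theory puts a positive form on it. The same positivity, applied to the strata of a degenerate fiber, proves that the weight and monodromy filtrations agree \cite{Sai88}. Its $p$-adic counterpart is what one needs to pass from semisimple local zeta factors to the true ones \cite{Rap90}. Igusa varieties, however, live in characteristic $p$, where no positive form is available.

The aim of the present paper is to prove unitarity for their pure cohomology nevertheless.

\subsection{Main results}\label{sec:main}
Fix primes $\ell\neq p$, and put $k=\bar\F_p$ and $\Lambda=\bar\Q_\ell$. Let $(G,X)$ be a Shimura datum of Hodge type, with a parahoric integral model in the sense of Kisin--Pappas \cite{KP18}. Let $\Ig^b$ be the perfect Igusa variety over a central leaf with isocrystal $b$, and let $d$ be its dimension. It carries an action of $J_b(\Q_p)\times G(\Afp)$, where $J_b$ is the automorphism group of the isocrystal.

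Let $\cV$ be the first cohomology of the universal abelian scheme. Up to twist, every irreducible automorphic local system is a summand of some $\cV^{\otimes m}$. Denote by
\[
\sH^d(\Ig^b,\cV^{\otimes m})\subset H^d_c(\Ig^b,\cV^{\otimes m})
\]
the part of top weight $d+m$. It surjects onto the interior cohomology, that is, the image of $H^d_c$ in $H^d$. We normalize the group action so that it preserves the cup product, see \eqref{eq:normalized}. For $m=0$ this does not change the action of $G(\Afp)$.

\begin{theorem}[Theorem \ref{thm:tower}, Section \ref{sec:shimura}]\label{thm:A}
There is an isomorphism $\iota\colon\Lambda\cong\CC$, depending only on $p$ and $\ell$, with the following property. For every Igusa variety as above and every $m\geq0$, all irreducible subquotients of
\[
\sH^d(\Ig^b,\cV^{\otimes m})\otimes_{\Lambda,\iota}\CC
\]
are unitary representations of $J_b(\Q_p)\times G(\Afp)$.
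\end{theorem}

For basic $b$ this is the unitarity of automorphic forms on a definite group. For Igusa curves and $m=0$ it follows from the positivity of the Rosati involution. To our knowledge, no general statement was known in higher dimension. There is no restriction on the depth, the genericity or the endoscopic type of the constituents. The condition on the weight is necessary: already for Igusa curves, the classes of weight $0$ in $H^1_c$ have non-unitary central characters.

The geometric input is a positivity statement on open varieties. For a smooth connected quasi-projective $k$-variety $Y$ of dimension $d$, let $\sH^d(Y)$ be the weight $d$ part of $H^d_c(Y,\Lambda)$. A class in $\sH^d(Y)$ is \emph{primitive} if it is killed by the Chern class of some ample line bundle. If $Y$ is quasi-affine, then every class is primitive.

\begin{theorem}[Section \ref{sec:chern}]\label{thm:B}
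There is an isomorphism $\iota\colon\Lambda\cong\CC$ with the following property. Let $Y_1,Y_2$ be smooth connected quasi-projective $k$-varieties of the same dimension $d$. Let $\gamma$ be a $d$-cycle on $Y_1\times Y_2$ with rational coefficients, whose support is proper over both factors. Let $0\neq v\in\sH^d(Y_1)$. If $v$ and $\gamma_*v$ are primitive and $\gamma^*\gamma_*v=\lambda v$, then $\iota(\lambda)\in\R_{\geq0}$.
\end{theorem}

For complex projective varieties, such inequalities are due to Serre \cite{Ser60}. For projective varieties in characteristic $p$ they are predicted by the standard conjectures \cite{Kle68}. The required positivity is known for curves by Weil, and for abelian varieties by \cite{Mil02} together with \cite{OAI26}, after the case of fourfolds in \cite{Anc21}. The closest result for arbitrary varieties that we know is Xie's theorem \cite{Xie24} on eigenvalues of endomorphisms of smooth projective varieties. Our method is different.

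These results fall short of the weight--monodromy conjecture for Shimura varieties, which motivates them, and we claim no new case of it. There are two limitations. First, we control constituents only, and do not prove that the representation in Theorem \ref{thm:A} is semisimple. Second, we expect that every $\iota$ works, but prove this only for constituents whose Galois conjugates do not occur outside the middle degree, see Proposition \ref{prop:all}.

\subsection{Strategy of proof}
Theorem \ref{thm:B} is proved by showing that a certain field of algebraic numbers has a real embedding. The proof of Theorem \ref{thm:A} then takes three steps.
\begin{enumerate}
\item In Section \ref{sec:lines} we study cohomology classes against which the intersection numbers of divisors lie in a number field $E$. If $E$ has no real embedding, we find a product of ample classes that kills such a class on a large product of varieties. This contradicts hard Lefschetz.
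\item In Section \ref{sec:chern} we turn $\gamma$ into a Chern class of a vector bundle. On its projective bundle, $v$ and $\gamma_*v$ combine to a class as in (1), with $E$ generated by the square root of a positive rational multiple of $\lambda$.
\item In Section \ref{sec:towers} we deduce unitarity for any group acting on a polarized tower.
\end{enumerate}
The idea of deducing positivity from hard Lefschetz on a projective bundle is due to Bloch--Gieseker \cite{BG71} and Fulton--Lazarsfeld \cite{FL83}. The use of Frobenius to separate K\"unneth components is due to Katz--Messing \cite{KM74}. The passage to high powers is in the spirit of \cite{Del80}.

\section{Weights and correspondences}

In this section we collect the cohomological facts that we need. Cohomology has coefficients in $\Lambda$, and we trivialize Tate twists over $k$. We write the same symbol for a line bundle and its first Chern class.

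\subsection{Weights}
Let $V$ be a separated $k$-scheme of finite type. Choose a model over a finite field $\F_q$, with Frobenius endomorphism $F$. By \cite[3.3]{Del80}, the eigenvalues of $F^*$ on $H^i_c(V)$ are Weil numbers of weight at most $i$. We denote by $\sH^i(V)$ the sum of the generalized eigenspaces of weight $i$. It does not depend on the model. The groups $\sH^*$ satisfy the K\"unneth formula. They are preserved by proper pullback, by extension by zero, and by products with Chern classes and cycle classes.

Let $T$ be an integral projective variety of dimension $n$. We normalize its intersection complex $\IC_T$ so that it is $\Lambda$, in degree $0$, on the smooth locus. We use the following results of \cite[4.2, 5.3, 5.4]{BBD82}. The complex $\IC_T$ is pure of weight $0$, and is compatible with products and smooth pullback. Its cohomology $\IH^*(T)$ is a module over $H^*(T)$. For every ample class $L$, the map $L^j\colon\IH^{n-j}(T)\to\IH^{n+j}(T)$ is bijective.

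The canonical map $\Lambda\to\IC_T$ gives an $H^*(T)$-linear map $H^*_c(V)\to\IH^*(T)$ for every open $V\subset T$.

\begin{lemma}\label{lem:inject}
If $V\subset T$ is smooth and open, then $\sH^i(V)\to\IH^i(T)$ is injective.
\end{lemma}
\begin{proof}
The kernel of $H^i_c(V)\to\IH^i(T)$ is a quotient of $H^{i-1}(T\setminus V,\IC_T)$. This group has weights at most $i-1$, because $T\setminus V$ is proper.
\end{proof}

The next lemma is the argument of Bloch--Gieseker \cite{BG71}.

\begin{lemma}\label{lem:mixed}
Let $N\geq1$ and let $L_1,\dots,L_N\in\Pic(T)_\Q$ be ample. Then $L_1\cdots L_N$ is injective on $\IH^{n-N}(T)$.
\end{lemma}
\begin{proof}
We may assume that the $L_i$ are line bundles. Let $P$ be the bundle of rank one quotients of $L_1\oplus\dots\oplus L_N$. Its tautological class $\zeta$ is ample, and $\sum_j(-1)^jc_j\zeta^{N-j}=0$, where $c_j$ is the $j$-th elementary symmetric function of the $L_i$. Suppose that $x\in\IH^{n-N}(T)$ is killed by $c_N$. Then
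\[
\sum_{j<N}(-1)^jc_j\zeta^{N-1-j}x\in\IH^{\dim P-1}(P)
\]
is killed by $\zeta$, so it vanishes by hard Lefschetz. Its coefficient of $\zeta^{N-1}$ in the projective bundle formula is $x$.
\end{proof}

\subsection{Correspondences}\label{sec:corr}
Let $Y_1,Y_2$ be smooth connected quasi-projective varieties of dimension $d$. Let $\pt\in H^{2d}_c(Y_i)$ be the class of a point. A \emph{correspondence} is a $d$-cycle $\gamma$ on $Y_1\times Y_2$ with rational coefficients whose support $|\gamma|$ is proper over both factors. It has a class $\cl(\gamma)\in H^{2d}_{|\gamma|}(Y_1\times Y_2)$.

For $v\in H^d_c(Y_1)$, properness over $Y_1$ makes $\cl(\gamma)\cup\mathrm{pr}_1^*v$ a class in $H^{3d}_c(Y_1\times Y_2)$. We define $\gamma_*v\in H^d_c(Y_2)$ by writing its K\"unneth component of type $(2d,d)$ as $\pt\otimes\gamma_*v$. Exchanging the factors defines $\gamma^*$. Both maps preserve $\sH^d$. If $\gamma=(a,b)_*[Z]$ with $Z$ smooth and $a,b$ finite, then $\gamma_*=b_!a^*$ and $\gamma^*=a_!b^*$, where $a_!,b_!$ are the Gysin maps.

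\begin{lemma}\label{lem:algebraic}
The eigenvalues of $\gamma^*\gamma_*$ on $\sH^d(Y_1)$ are algebraic numbers.
\end{lemma}
\begin{proof}
By \cite[Theorem 4.1]{dJ96} there are alterations $f_i\colon U_i\to Y_i$, of degree $e_i$ say, and open immersions $j_i\colon U_i\to X_i$ into smooth connected projective varieties. The maps $u_i=j_{i!}f_i^*\colon\sH^d(Y_i)\to H^d(X_i)$ are injective, by $f_{i!}f_i^*=e_i$ and Lemma \ref{lem:inject}.

The refined pullback of $\gamma$ is represented by a cycle on the preimage of $|\gamma|$. This is a correspondence between $U_1$ and $U_2$, and it acts by $f_2^*\gamma_*f_{1!}$. Its support is closed in $U_1\times X_2$ and in $X_1\times U_2$. Hence its closure $\bar\gamma$ in $X_1\times X_2$ satisfies
\[
\bar\gamma_*u_1=e_1u_2\gamma_*,\qquad \bar\gamma^*u_2=e_2u_1\gamma^*.
\]
It remains to recall that the characteristic polynomial of the algebraic correspondence $\bar\gamma^*\bar\gamma_*$ on $H^d(X_1)$ has rational coefficients \cite[Theorem 2]{KM74}.
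\end{proof}

\section{Lefschetz lines}\label{sec:lines}

In this section we show that hard Lefschetz forces certain number fields to have a real embedding. Fix a number field $E\subset\Lambda$.

\begin{definition}
A \emph{Lefschetz line} over $E$, of length $N\geq1$, consists of an integral projective variety $T$ of some dimension $n$, a subspace $\fa\subset\Pic(T)_\Q$ containing an ample class, and non-zero classes $x\in\IH^{n-N}(T)$ and $y\in\IH^{n+N}(T)$, such that:
\begin{enumerate}
\item every product of $N+1$ elements of $\fa$ kills $x$;
\item for every product $P$ of $N$ elements of $\fa$, one has $Px=\deg(P)\,y$ with $\deg(P)\in E$.
\end{enumerate}
It \emph{realizes} $z\in E$ if there are nef classes $a,b\in\fa$ and a product $\Omega$ of $N-1$ nef classes in $\fa$ with
\[
\deg(a\Omega)=1,\qquad\deg(b\Omega)=z.
\]
\end{definition}

By the K\"unneth formula, the product $(T\times T',\fa+\fa',x\otimes x',y\otimes y')$ of two Lefschetz lines is a Lefschetz line of length $N+N'$. Indeed, let $P$ and $P'$ be monomials in $\fa$ and $\fa'$ of total length $N+N'$. If $P$ has length $N$, then $\deg(PP')=\deg(P)\deg(P')$. Otherwise $PP'$ kills $x\otimes x'$ by (1).

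\begin{lemma}\label{lem:chain}
For $0\leq j\leq m$, let a Lefschetz line $(T_j,\fa_j,x_j,y_j)$ realize $z_j$ by means of $a_j,b_j,\Omega_j$. Choose $c_j\in\{a_j,b_j\}$. On the product of these lines put
\[
\Omega=\prod_{j=0}^m\Omega_j\cdot\prod_{j=0}^{m-1}(c_j+a_{j+1}).
\]
Then for $e\in\fa_i$ we have $\deg(e\Omega)=\deg(e\Omega_i)\prod_{j<i}\deg(c_j\Omega_j)$.
\end{lemma}
\begin{proof}
Expand $e\prod_j(c_j+a_{j+1})$. A monomial contributes only if it has exactly one factor from each $\fa_j$. The class $e$ already supplies the factor from $\fa_i$. So the brackets with $j=i-1,i-2,\dots$ must successively supply $c_j$, and those with $j=i,i+1,\dots$ must supply $a_{j+1}$. The formula follows from $\deg(a_j\Omega_j)=1$.
\end{proof}

\begin{proposition}\label{prop:real}
Suppose that $E$ is generated by elements realized by Lefschetz lines over $E$. Then $E$ has a real embedding.
\end{proposition}
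\begin{proof}
Let $z_0,z_1,\dots$ be finitely many realized generators. Apply Lemma \ref{lem:chain} with $c_j=a_j$. For rational numbers $r_j>0$, the nef classes $a_0$ and $\sum r_jb_j$ then realize $\sum r_jz_j$. So some realized element $z$ generates $E$.

Suppose that $E$ has no real embedding. Then the minimal polynomial $f$ of $z$ is positive on $\R$. By P\'olya's theorem \cite[Theorem 56]{HLP52}, all coefficients of $(1+t)^jf(t)$ are positive for large $j$. We obtain a relation
\begin{equation}\label{eq:relation}
\sum_{i=0}^m r_iz^i=0,\qquad r_i\in\Q_{>0},\quad m\geq e:=[E:\Q].
\end{equation}
Take $m+1$ copies of a line realizing $z$, and apply Lemma \ref{lem:chain} with $c_j=b_j$. This gives a Lefschetz line $(T,\fa,x,y)$ of some length $N$, nef classes $a_0,\dots,a_m\in\fa$, and a product $\Omega$ of $N-1$ nef classes, such that $\deg(a_i\Omega)=z^i$.

We now make all classes ample while keeping a relation like \eqref{eq:relation}. Fix an ample $\alpha\in\fa$ and a rational number $\varepsilon>0$. Let $\Omega_\varepsilon$ be obtained by adding $\varepsilon\alpha$ to each factor of $\Omega$, and put
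\[
u_i(\varepsilon)=\deg\big((a_i+\varepsilon\alpha)\Omega_\varepsilon\big)\in E.
\]
This is a polynomial in $\varepsilon$ with coefficients in $E$ and constant term $z^i$. For small $\varepsilon$, the elements $u_0(\varepsilon),\dots,u_{e-1}(\varepsilon)$ therefore form a $\Q$-basis of $E$. Put $r_i(\varepsilon)=r_i$ for $i\geq e$, and define $r_i(\varepsilon)\in\Q$ for $i<e$ by
\[
\sum_{i=0}^m r_i(\varepsilon)u_i(\varepsilon)=0.
\]
By Cramer's rule and \eqref{eq:relation}, $r_i(\varepsilon)$ tends to $r_i$ as $\varepsilon\to0$. Hence $L=\sum_i r_i(\varepsilon)(a_i+\varepsilon\alpha)$ is ample for small $\varepsilon$. Now $L\Omega_\varepsilon$ is a product of $N$ ample classes that kills $x$. This contradicts Lemma \ref{lem:mixed}.
\end{proof}

\section{Correspondences as Chern classes}\label{sec:chern}

Our goal in this section is to prove Theorem \ref{thm:B}. If $d=0$, then $\gamma\in\Q$ and $\lambda=\gamma^2$. So we assume that $d\geq1$ and $\lambda\neq0$. Put $v_1=v$ and $v_2=\gamma_*v$, so that $\gamma^*v_2=\lambda v_1$ and $v_2\neq0$.

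Choose very ample line bundles $h_i$ on $Y_i$ with $h_iv_i=0$. Let $\bar Y_i$ be the closure of $Y_i$ in a corresponding projective embedding, and let $n_i$ be its degree. Choose $s\in\Lambda$ with
\begin{equation}\label{eq:s}
s^2n_1n_2=\lambda.
\end{equation}
The number $s$ is algebraic by Lemma \ref{lem:algebraic}.

We work on the open subset
\[
B=B_1\cup B_2\subset\bar Y_1\times\bar Y_2,\qquad B_1=Y_1\times\bar Y_2,\quad B_2=\bar Y_1\times Y_2,
\]
with the ample class $\eta=h_1+h_2$. It may be singular. However, $|\gamma|$ is closed in $B$ and lies in the smooth open subset $Y_1\times Y_2$. By excision, $\cl(\gamma)$ defines a class in $H^{2d}(B)$.

Extend $x_1=v_1\otimes1\in\sH^d(B_1)$ and $x_2=1\otimes v_2\in\sH^d(B_2)$ by zero to $B$, and put
\[
x=sn_1x_1+x_2\in\sH^d(B).
\]
Since $h_iv_i=0$, we have $\eta^jx_1=v_1\otimes h_2^j$ and $\eta^jx_2=h_1^j\otimes v_2$. Therefore
\begin{equation}\label{eq:eta}
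\eta^dx=sn_1n_2\,v_1\otimes\pt+n_1\,\pt\otimes v_2,\qquad\eta^{d+1}x=0.
\end{equation}

\subsection{The vector bundle}

\begin{lemma}\label{lem:K}
There is $\kappa\in K_0(B)_\Q$ whose Chern character $\Gamma=\ch(\kappa)$ lies in $H^{2d}(B)$ and satisfies $\Gamma x=s\eta^dx$.
\end{lemma}
\begin{proof}
Write $\gamma=\sum m_Z[Z]$. Each $\cO_Z$ is a perfect complex on $B$, since it is supported in the smooth locus. As $B$ is quasi-projective, it has a finite resolution by vector bundles. Put $\kappa_0=\sum m_Z[\cO_Z]$.

The Chern character of a perfect complex supported on $Z$ lifts functorially to cohomology with supports in $Z$. On a smooth variety, the leading term of this lift for $\cO_Z$ is the cycle class of $Z$, see \cite{Ive76,Gil81}. By excision, $\ch_d(\kappa_0)=\cl(\gamma)$.

Define all varieties, cycles and bundles over $\F_q$. Let $F_1,F_2$ be the partial Frobenius endomorphisms of $\bar Y_1\times\bar Y_2$. They preserve $B_1$ and $B_2$, and act invertibly on cohomology. The operator $F_1^*F_2^*$ multiplies $\ch_j(\kappa_0)$ by $q^j$. So applying a rational polynomial in $F_1^*F_2^*$ to $\kappa_0$ gives a class $\kappa_1$ with $\ch(\kappa_1)=\cl(\gamma)$.

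Consider the operators $F^*$ on $\sH^j(\bar Y_2)$ and $q^d(F^*)^{-1}$ on $\sH^j(\bar Y_1)$. Their eigenvalues have weights $j$ and $2d-j$ respectively. Weil numbers of different weights are not conjugate over $\Q$. By the Chinese remainder theorem, there is a polynomial $\Pi\in\Q[t]$ that sends these operators to $1$ for $j=d$ and to $0$ for $j\neq d$. Put $\kappa=\Pi(F_2^*)\kappa_1$. Since $F_1^*F_2^*\cl(\gamma)=q^d\cl(\gamma)$, we have
\[
\Gamma=\Pi(F_2^*)\cl(\gamma)=\Pi\big(q^d(F_1^*)^{-1}\big)\cl(\gamma).
\]
The class $x_1$ is fixed by $F_2^*$. Hence, in $\sH^{3d}(B_1)=\bigoplus_j\sH^{3d-j}(Y_1)\otimes\sH^j(\bar Y_2)$,
\[
\Gamma x_1=\Pi(F_2^*)\big(\cl(\gamma)x_1\big)=\pt\otimes\gamma_*v_1=\pt\otimes v_2.
\]
Likewise $x_2$ is fixed by $F_1^*$, and the second expression for $\Gamma$ gives $\Gamma x_2=\lambda\,v_1\otimes\pt$. Thus $\Gamma x=\lambda\,v_1\otimes\pt+sn_1\,\pt\otimes v_2$. This equals $s\eta^dx$ by \eqref{eq:s} and \eqref{eq:eta}.
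\end{proof}

\begin{lemma}\label{lem:bundle}
There are a vector bundle $\cE$ on $B$ of rank $r>d$ and a number $\sigma\in\Q^\times s$ such that
\[
c_d(\cE)x=(-1)^{d-1}\sigma\eta^dx,\qquad c_j(\cE)x=0\quad\text{for }j\neq0,d.
\]
\end{lemma}
\begin{proof}
Write $M\kappa=[\cE_1]-[\cE_2]$ with an integer $M>0$ and vector bundles $\cE_i$. Choose a surjection $\cO(-u\eta)^{r}\to\cE_2$ with $u\in\Z$ and $r>d$, and let $\cE_3$ be its kernel. The bundle $\cE=(\cE_1\oplus\cE_3)(u\eta)$ has
\[
\ch(\cE)=r+M\Gamma e^{u\eta}.
\]
By \eqref{eq:eta} and Lemma \ref{lem:K}, polynomials in $\eta$ and $\Gamma$ act on $x$ through the ring $\Lambda[\eta]/(\eta^{d+1})$, with $\Gamma$ acting as $s\eta^d$. In this ring $\ch(\cE)$ becomes $r+Ms\eta^d$. Newton's identities give the claim with $\sigma=(d-1)!\,Ms$.
\end{proof}

\subsection{The associated Lefschetz line}

\begin{proposition}\label{prop:line}
There is a Lefschetz line over $\Q(s)$ that realizes a generator of $\Q(s)$.
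\end{proposition}
\begin{proof}
Extend $\cE$ to a coherent sheaf $\bar\cE$ on $\bar Y_1\times\bar Y_2$. Let $T$ be the closure of $\PP(\cE)$ in $\operatorname{Proj}\operatorname{Sym}\bar\cE$. It is an integral projective variety of dimension $2d+r-1$. Let $\zeta$ be its tautological class and $\fa=\Q\eta+\Q\zeta$. The class $\eta$ is nef, and $L=\zeta+t\eta$ is ample for a large integer $t$.

Pull $x$ back to $\PP(\cE)$ and map it to $\IH^d(T)$. Put $N=d+r-1=\dim T-d$. The relation $\sum_j(-1)^jc_j(\cE)\zeta^{r-j}=0$ on $\PP(\cE)$ and Lemma \ref{lem:bundle} give
\begin{equation}\label{eq:relations}
\eta^{d+1}x=0,\qquad\zeta^rx=\sigma\eta^d\zeta^{r-d}x,\qquad\eta\zeta^rx=0.
\end{equation}
These identities hold in $H^*_c(\PP(\cE))$, hence in $\IH^*(T)$.

Put $y=\eta^d\zeta^{r-1}x$. The expression for $\eta^dx$ in \eqref{eq:eta} defines a class in $\sH^{3d}(Y_1\times Y_2)$, which is non-zero because $v_2\neq0$ and $d\geq1$. By the projective bundle formula, $y$ is thus the image of a non-zero class in $\sH^*(\PP(\cE)|_{Y_1\times Y_2})$. Lemma \ref{lem:inject} shows that $y\neq0$, and hence $x\neq0$, in $\IH^*(T)$.

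By \eqref{eq:relations}, all monomials of length $N+1$ in $\eta,\zeta$ kill $x$. In length $N$ we find
\[
\deg(\eta^d\zeta^{N-d})=1,\qquad\deg(\zeta^N)=\sigma,\qquad\deg(\eta^i\zeta^{N-i})=0\quad\text{for }i\neq0,d.
\]
So $(T,\fa,x,y)$ is a Lefschetz line over $\Q(s)$. Take $\Omega=L^{N-1}$. Then
\[
\deg(\eta\Omega)=\binom{N-1}{d-1}t^{d-1}\in\Q_{>0},\qquad\deg(L\Omega)=\binom Ndt^d+\sigma.
\]
A positive multiple of $\eta$ and the class $L$ therefore realize the generator $\binom Ndt^d+\sigma$ of $\Q(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $S\subset\Lambda$ be the set of all numbers $s$ obtained in \eqref{eq:s}, as $d$, the varieties and all other data vary. Let $S_0\subset S$ be finite. By Proposition \ref{prop:line}, the number field $\Q(S_0)$ is generated by elements realized by Lefschetz lines over $\Q(S_0)$. By Proposition \ref{prop:real}, its finite set of real embeddings is non-empty.

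The inverse limit of these sets is non-empty, so $\Q(S)$ has a real embedding. Extend it to an isomorphism $\iota\colon\Lambda\cong\CC$. Then $\iota(\lambda)=n_1n_2\,\iota(s)^2\geq0$ in all cases.
\end{proof}

\section{Unitarity for towers}\label{sec:towers}

From now on we identify $\Lambda$ with $\CC$ by an isomorphism $\iota$ as in Theorem \ref{thm:B}. Let $\bG$ be a unimodular locally profinite group.

\subsection{Polarized towers}

\begin{definition}
A \emph{polarized tower} of dimension $d$ is a perfect $k$-scheme $\fY$ with a right action of $\bG$, together with the following data.
\begin{enumerate}
\item A compact open subgroup $K_0\subset\bG$ and a smooth quasi-projective $k$-scheme $Y_{K_0}$ of pure dimension $d$, such that $\fY$ is a pro-\'etale $K_0$-torsor over the perfection of $Y_{K_0}$.
\item An ample line bundle $h$ on $Y_{K_0}$ whose class in $\Pic(\fY)_\Q$ is $\bG$-invariant.
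\end{enumerate}
An \emph{equivariant abelian scheme} is an abelian scheme $\pi\colon A\to Y_{K_0}$ of relative dimension $e\geq1$, with a polarization $\theta$ of constant degree and quasi-isogenies $\phi_g\colon A\to g^*A$ over $\fY$ for $g\in\bG$. We require that the $\phi_g$ satisfy the cocycle relation, that they are the tautological identifications for $g\in K_0$, and that $\phi_g^*g^*\theta=\nu_g\theta$ for locally constant functions $\nu_g\colon\fY\to\Q_{>0}$.
\end{definition}

For open $K\subset K_0$, the quotient $\fY/K$ is the perfection of a unique finite \'etale cover $Y_K$ of $Y_{K_0}$. Put $\cV=R^1\pi_*\Lambda$ and fix $m\geq0$. For $m=0$ no abelian scheme is needed. The group $\bG$ acts on $\varinjlim_KH^d_c(Y_K,\cV^{\otimes m})$ by $gv=\phi_g^*g^*v$. Let $\sP$ be the subrepresentation of classes of weight $d+m$ that are killed by $h$. It is admissible, and $\sP^K$ is the corresponding subspace of $H^d_c(Y_K,\cV^{\otimes m})$.

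An element $g$ need not preserve the models $Y_K$. For small $K$, it identifies the perfections of $Y_K$ and $Y_{g^{-1}Kg}$. On each connected component, a common Frobenius cover maps to both by finite radicial morphisms, of degrees $p^j$ and $p^i$ respectively. The ratios $p^{i-j}$ define a locally constant function $\delta_g\colon\fY\to p^\Z$, independent of all choices. Both $\delta$ and $\nu$ are cocycles, trivial on $K_0$. So the formula
\begin{equation}\label{eq:normalized}
\rho(g)v=\delta_g^{-1/2}\,\nu_g^{-m/2}\cdot gv
\end{equation}
defines an action of $\bG$ on $\sP$, which we call the \emph{normalized action}. When the functions $\delta_g$ and $\nu_g$ are constant, it is a twist of the natural action by a character.

\begin{theorem}\label{thm:tower}
Every irreducible subquotient of $(\sP,\rho)$ is unitary.
\end{theorem}

\subsection{A trace inequality}
Fix an open subgroup $K\subset K_0$. Let $\mathcal H_K$ be the Hecke algebra of real-valued compactly supported bi-$K$-invariant functions on $\bG$, with the involution $f^\dagger(g)=f(g^{-1})$.

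\begin{proposition}\label{prop:trace}
For every $f\in\mathcal H_K$ we have $\tr\big(\rho(f^\dagger)\rho(f)\mid\sP^K\big)\in\R_{\geq0}$.
\end{proposition}
\begin{proof}
\emph{Step 1: passage to constant coefficients.}
Let $W\to Y_K$ be the $m$-fold fiber power of $A\times\PP^{e-1}$. It is smooth of dimension $D=d+m(2e-1)$. For $m=0$ it is $Y_K$, and this step is empty.

Let $\vartheta$ be the pullback of the Poincar\'e bundle along $(1,\theta)$. It is relatively ample, and $[n]^*\vartheta=n^2\vartheta$. Let $\xi$ be the hyperplane class of $\PP^{e-1}$. Write $\vartheta_i,\xi_i$ for these classes on the $i$-th factor of $W$.

By Lieberman's trick, the Leray spectral sequence identifies $H^d_c(Y_K,\cV^{\otimes m})$ with the subspace of $H^{d+m}_c(A^m)$ on which $[n]^*$ acts by $n$ for each factor. Define
\[
\epsilon\colon\sP^K\to\sH^D(W),\qquad\epsilon(v)=v\cdot\prod_{i=1}^m\sum_{j=0}^{e-1}(-\vartheta_i)^j\xi_i^{e-1-j}.
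\]
This map is injective by the projective bundle formula. We have $v\vartheta_i^e=0$, since $[n]^*$ on the $i$-th factor has no eigenvalue $n^{2e+1}$. Also $\xi_i^e=0$. Hence $\vartheta_i+\xi_i$ kills $\epsilon(v)$. So does $h$, and $Ch+\sum_i(\vartheta_i+\xi_i)$ is ample for large $C$. Thus the image of $\epsilon$ consists of classes that are primitive on each component of $W$.

\emph{Step 2: Hecke operators.}
Let $g\in\bG$ and $K'=K\cap gKg^{-1}$. Let $b\colon\fY/K'\to\fY/K$ be the projection, and let $a\colon\fY/K'\to\fY/K$ be the map induced by $g$. Both are finite \'etale. Write $a_*,b_*$ for summation over their fibers. By the cocycle relation, $\phi=\phi_g$ descends to a quasi-isogeny $b^*A\to a^*A$.

Let $Z$ be a connected component of $\fY/K'$, and let $\delta,\nu$ be the values of $\delta_g,\nu_g$ on it. Restricting $a,b$ to $Z$, we get operators on $\sP^K$:
\[
t_Z=\delta^{-1/2}\nu^{-m/2}\,b_*\phi^*a^*,\qquad t_Z^\dagger=\delta^{1/2}\nu^{m/2}\,a_*(\phi^*)^{-1}b^*.
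\]
If $K$ has volume $1$, the characteristic functions of $KgK$ and $Kg^{-1}K$ act through $\rho$ by $\sum_Zt_Z$ and $\sum_Zt_Z^\dagger$. Consequently
\begin{equation}\label{eq:hecke}
\rho(f)=\sum_Zr_Zt_Z,\qquad\rho(f^\dagger)=\sum_Zr_Zt_Z^\dagger,
\end{equation}
with real numbers $r_Z$, where $Z$ now runs over the components for finitely many $g$.

\emph{Step 3: cycles.}
We claim that for each $Z$ there are a correspondence $\gamma_Z$ between two components of $W$ and a real number $c_Z>0$ such that
\begin{equation}\label{eq:cycle}
\gamma_{Z*}\,\epsilon=c_Z\,\epsilon\,t_Z,\qquad\gamma_Z^*\,\epsilon=c_Z\,\epsilon\,t_Z^\dagger.
\end{equation}
Choose a smooth model $Z_0$ of $Z$ on which $a,b$ and $\phi$ are defined. A sufficiently high Frobenius cover of the component of $Y_{K'}$ will do. Let $p^i,p^j$ be the inseparable degrees of $a,b\colon Z_0\to Y_K$. Then $a_!=p^ia_*$, $b_!=p^jb_*$ and $\delta=p^{i-j}$.

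Choose an integer $n>0$ such that $n\phi$ is an isogeny and $\nu'=n^2\nu$ is an integer. Let $\psi$ be the endomorphism of $\PP^{e-1}$ raising the coordinates to the power $\nu'$. Then
\[
\Phi=(n\phi\times\psi)^m\colon b^*W\to a^*W
\]
is finite of degree $(\nu')^{m(2e-1)}$. Its pullback is bijective on cohomology, and multiplies each $\vartheta_i$ and $\xi_i$ by $\nu'$. Put $u=n^m(\nu')^{m(e-1)}$, so that $\deg\Phi=u^2\nu^m$. Using $\Phi_!\Phi^*=\deg\Phi$, we obtain
\[
\Phi^*\epsilon=u\,\epsilon\,\phi^*,\qquad\Phi_!\,\epsilon=u\nu^m\,\epsilon\,(\phi^*)^{-1}.
\]
Let $\gamma_Z$ be the pushforward of $[b^*W]$ under $(a\circ\Phi,b)$. Then $\gamma_{Z*}=p^jb_*\Phi^*a^*$ and $\gamma_Z^*=p^ia_*\Phi_!b^*$. This gives \eqref{eq:cycle} with $c_Z=p^{(i+j)/2}u\nu^{m/2}$.

\emph{Step 4: conclusion.}
The trace of $(\sum r_Zt_Z^\dagger)(\sum r_Zt_Z)$ is a continuous function of the $r_Z$. So we may assume that $r_Z\in c_Z\Q$ for all $Z$. By \eqref{eq:cycle}, the two sums in \eqref{eq:hecke} then act on $\epsilon(\sP^K)$ as $\gamma_*$ and $\gamma^*$ for a single cycle $\gamma$ with rational coefficients.

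Write $\gamma=\sum\gamma_{\alpha\beta}$ according to the pairs of connected components of $W$. The space $\epsilon(\sP^K)$ is the direct sum of its parts on these components. Hence its trace of $\gamma^*\gamma_*$ is the sum of the traces of the operators $\gamma_{\alpha\beta}^*\gamma_{\alpha\beta*}$. By Step 1 and Theorem \ref{thm:B}, all their eigenvalues lie in $\R_{\geq0}$.
\end{proof}

\subsection{From traces to unitarity}

\begin{lemma}\label{lem:unitary}
Let $\mathcal A$ be a unital real algebra with an involution $\dagger$, and let $V$ be a finite-dimensional complex $\mathcal A$-module. Suppose that $\tr(u^\dagger u\mid V)\in\R_{\geq0}$ for all $u\in\mathcal A$. Then every simple subquotient $M$ of $V$ has an inner product for which $u^\dagger$ is the adjoint of $u$.
\end{lemma}
\begin{proof}
Put $\tau(u)=\operatorname{Re}\tr(u+u^\dagger\mid V)$. Then $\tau(uu')=\tau(u'u)$ and $\tau(u^\dagger)=\tau(u)$. The form $\tau(u^\dagger u')$ is symmetric and positive semidefinite. Its radical $\mathcal N$ is a two-sided ideal of finite codimension, stable under $\dagger$.

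For $u\in\mathcal N$ we have $\tau(u^j)=0$ for all $j\geq1$. So the eigenvalues of $u$ and $u^\dagger$, taken together with their complex conjugates, have vanishing power sums. Thus $u$ is nilpotent on $V$. The complex span of the image of $\mathcal N$ in $\operatorname{End}(M)$ is then an ideal of traceless elements, hence zero.

It follows that $M$ is a quotient of the left module $(\mathcal A/\mathcal N)\otimes\CC$. On this module $\tau$ defines an inner product of the required kind. Taking an orthogonal complement exhibits $M$ as a submodule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Let $\Pi$ be an irreducible subquotient. For all small $K$, the space $\Pi^K$ is a simple subquotient of the $\mathcal H_K$-module $\sP^K$. By Proposition \ref{prop:trace} and Lemma \ref{lem:unitary}, it has an invariant inner product. By Schur's lemma this is unique up to a positive scalar. Normalize these inner products on one non-zero vector of $\Pi$. They are then compatible as $K$ shrinks, and define a $\bG$-invariant inner product on $\Pi$.
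\end{proof}

\subsection{Dependence on $\iota$}
We can remove the choice of $\iota$ when there is no cancellation in the Euler characteristic.

\begin{proposition}\label{prop:all}
Assume that $m=0$, that $h$ vanishes in $\Pic(\fY)_\Q$, and that each $\delta_g$ is constant. Let $\Pi$ be an irreducible subquotient of $\sP$ for the natural action. Suppose that no conjugate of $\Pi$ under $\operatorname{Aut}(\Lambda)$ is a subquotient of $\varinjlim_KH^i_c(Y_K)$ for any $i\neq d$. Then $(\Pi\otimes_{\Lambda,\iota'}\CC)\otimes\delta^{-1/2}$ is unitary for every isomorphism $\iota'\colon\Lambda\cong\CC$.
\end{proposition}
\begin{proof}
Let $t=b_*a^*$ be a Hecke operator of level $K$, defined over $\F_q$. By Fujiwara's trace formula \cite{Fuj97}, the alternating trace of $t(F^*)^n$ on $H^*_c(Y_K)$ is an integer for all large $n$. It equals $\sum_\alpha c_\alpha\alpha^n$, where $c_\alpha$ is the alternating trace of $t$ on the generalized $\alpha$-eigenspace of $F^*$. Hence $\tau(c_\alpha)=c_{\tau(\alpha)}$ for all $\tau\in\operatorname{Aut}(\Lambda)$.

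Summing over $\alpha$ of weight $d$, we see that the weight $d$ part of $\sum_i(-1)^iH^i_c(Y_K)$ has a rational character. So $\Pi$ and $\Pi^\tau$ have the same multiplicity in it. By hypothesis they occur only in degree $d$, where the weight $d$ part is $\sP^K$. Thus every $\Pi^\tau$ is a subquotient of $\sP$. Write $\iota'=\iota\circ\tau$ and apply Theorem \ref{thm:tower} to $\Pi^\tau$.
\end{proof}

\section{Shimura varieties}\label{sec:shimura}

We return to the setting of Section \ref{sec:main}. Let $\mathscr S$ be the Kisin--Pappas model, with sufficiently small level $K^p$ away from $p$. It is finite over a Siegel moduli space. It therefore carries a polarized abelian scheme $A$, whose Hodge line bundle $\omega$ is ample.

We use two results on central leaves. First, a central leaf $C^b\subset\mathscr S_k$ is locally closed, smooth and equidimensional \cite[Corollary 5.3.1]{Kim19}. Second, $\Ig^b$ is a perfect scheme with an action of
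\[
\bG=J_b(\Q_p)\times G(\Afp),
\]
and it is a pro-\'etale torsor over the perfection of $C^b$ under a compact open subgroup $K_0=\Gamma_b\times K^p$, see \cite[Section 4.3]{DvHKZ24}. By construction, $A[p^\infty]$ is constant over $\Ig^b$. The group $\bG$ changes $A$ by quasi-isogenies that preserve the polarization up to positive rational factors.

\begin{proof}[Proof of Theorem \ref{thm:A}]
The group $\bG$ is unimodular, since $J_b$ and $G$ are reductive. The bundle $\omega$ is ample on $C^b$. It is trivial on $\Ig^b$, because it depends only on $A[p^\infty]$. So $\Ig^b$ is a polarized tower with $Y_{K_0}=C^b$ and $h=\omega$, and $A$ is an equivariant abelian scheme. The class $h$ acts by zero on cohomology, so $\sP=\sH^d(\Ig^b,\cV^{\otimes m})$. Now apply Theorem \ref{thm:tower}.
\end{proof}

The elements of $G(\Afp)$ act through \'etale morphisms of the models, so they have $\delta_g=1$. Hence Proposition \ref{prop:all} applies to the action of $\Gamma_b\times G(\Afp)$.

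Finally, the special fiber of the local model is the admissible locus \cite[Theorem 1.5]{AGLR}. Its Schubert cells pull back, along the local model diagram of \cite{KP18}, to the Kottwitz--Rapoport strata of $\mathscr S_k$. These strata are smooth, equidimensional and stable under prime-to-$p$ Hecke correspondences, which preserve $\omega$. Theorem \ref{thm:tower} therefore gives the following.

\begin{corollary}
Let $(Y_{K^p})_{K^p}$ be a Kottwitz--Rapoport stratum of dimension $d$, and let $m\geq0$. Consider the classes of weight $d+m$ in $\varinjlim H^d_c(Y_{K^p},\cV^{\otimes m})$ that are killed by $\omega$, with the normalized action of $G(\Afp)$. Every irreducible subquotient of this representation is unitary under $\iota$.
\end{corollary}

\end{document}
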